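\documentclass{amsart}
\usepackage{amsfonts}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\begin{document}

\title[Orbit spaces with focus-focus singularities]{Three-manifolds as orbit spaces with focus-focus singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{integrable Hamiltonian system, focus-focus singularity, Lagrangian fibration, Dehn surgery.}
\subjclass[2020]{37J39, 53D12, 57K30}

\begin{abstract}
We prove that every closed orientable three-manifold is the base of a Lagrangian
torus fibration whose only singularities are of focus-focus type. The total space is a
closed symplectic six-manifold with vanishing first Chern class. It can be chosen to have
the fundamental group of the base and arbitrarily large second Betti number.
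\end{abstract}
\maketitle

\section{Introduction}

The orbit space of an integrable Hamiltonian system carries an integral affine
structure \cite{Duistermaat}, and Zung \cite{Zung1} showed what a focus-focus
singularity does to it: an angle is cut out of the plane and its sides are glued by a
shear. The angle is always removed and never inserted, so these singularities act as
positive curvature. With two degrees of freedom this leaves very few possibilities.
If a closed symplectic 4-manifold has a Lagrangian fibration with only focus-focus
singularities, then the base is a sphere, a projective plane, a torus or a Klein
bottle, and a simply connected total space is diffeomorphic to the K3 surface
\cite{Zung2,LS,KS}. With three degrees of freedom the singular values form a link, and
the transverse local model is the same. It is natural to ask for the corresponding list,
especially since these are the simplest singular fibrations of the kind used in mirror
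symmetry \cite{SYZ,Gross,CBM}.

We show that the list contains \emph{every} closed orientable 3-manifold
(Theorem \ref{thm:main}). The total space has $c_1=0$, and it can be chosen with the
same fundamental group as the base and with $b_2$ as large as we please. In particular,
infinitely many simply connected non-K\"ahler symplectic 6-manifolds fibre in this way
over the 3-sphere (Corollary \ref{cor:sphere}). The reason is that focus-focus circles,
placed in a thin neighborhood of two intersecting closed geodesics, can perform Dehn
surgery on one of them (Proposition \ref{prop:surgery}). Earlier work is discussed in
Section \ref{section:examples}.

\section{Local structure}
\label{section:local}

By a \emph{focus-focus fibration} we mean a smooth proper surjection $\pi:X\to M$ with
connected fibres, from a symplectic 6-manifold to a 3-manifold, with the following
properties. The pull-backs of any two functions on $M$ Poisson commute. The critical
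points in each singular fibre form one circle. Near a critical point
$$\pi=(p_1q_1+p_2q_2,\ p_1q_2-p_2q_1,\ p_3)$$
in suitable symplectic coordinates on $X$ and a suitable chart of $M$. Thus over each
chart $\pi$ is an integrable system whose singularities are non-degenerate and of
focus-focus type. The action functions, normalized so that their flows have period $1$,
are integral affine coordinates on the set of regular values. Their differentials span
the period lattice $\Lambda$, which is identified with the fundamental group of the
fibre.

We first recall the model with two degrees of freedom. Write $t_+=\max(t,0)$, and give
the punctured plane with coordinates $(\xi,t)$ the two integral affine charts
\begin{equation}
\label{eq:node}
(\xi,t)\ \text{ off }\{t=0,\ \xi\ge0\},\qquad
(\xi+t_+,t)\ \text{ off }\{t=0,\ \xi\le0\}.
\end{equation}
This is the structure of \cite[Proposition 3]{Zung1} for $n=1$, written as in
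\cite[\S3.2.4]{KS}. By \cite[\S3]{Zung1} there is a singular Lagrangian fibration $Y\to D$ over
a disc, with a single focus-focus point, whose base is a neighborhood of the origin in
(\ref{eq:node}). The function $t$ generates a circle action on $Y$ which fixes the
focus-focus point, and $\pi_1(Y)=\Z$. After shrinking $D$, a Lagrangian disc transverse
to the singular fibre at a regular point is a section.

Now let $\alpha,\beta\in\R$, $\beta\ne0$, and $\alpha',\beta'\in\Z$. Put
$c=\alpha/\beta$, and give the complement of the line $L=\{t=0,\ x=cy\}$ in $\R^3$ the
charts
\begin{equation}
\label{eq:tube}
(x,y,t)\ \text{ off }\{t=0,\ x\ge cy\},\qquad
(x+t_+,y,t)\ \text{ off }\{t=0,\ x\le cy\}.
\end{equation}
The map
$$h(x,y,t)=(x+\alpha+\alpha't,\ y+\beta+\beta't,\ t)$$
preserves $L$ and the affine structure. We call the quotient by $h$ of a thin invariant
neighborhood of $L$ a \emph{tube}, and $dt$ its \emph{conormal}. A \emph{focus-focus
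structure} on a topological 3-manifold $M$ consists of a link $\Delta$ and an integral
affine structure on $M\setminus\Delta$, such that each component of $\Delta$ has a
neighborhood isomorphic to a tube.

The following proposition is a variant, for closed singular circles, of the
constructions in \cite{VuNgoc,CBM}.

\begin{prop}
\label{prop:realize}
Every focus-focus structure on a closed 3-manifold $M$ is induced by a focus-focus
fibration $\pi:X\to M$ with a Lagrangian section. The conormal of each tube represents a
loop which is contractible in $X$. If $M$ is orientable, then $c_1(X)=0$.
\end{prop}

{\it Proof}. Over $M\setminus\Delta$ take $X^\circ=T^*(M\setminus\Delta)/\Lambda$, with
its canonical form and its zero section. Two Lagrangian torus bundles with the same
period lattice and with given Lagrangian sections are identified by a unique
symplectomorphism which covers the identity and matches the sections
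\cite{Duistermaat}. It is therefore enough to construct a focus-focus fibration with a
Lagrangian section near the singular circle of a tube.

Let $\widetilde Y$ be the universal covering of $Y$. Its regular fibres are cylinders.
One generator $\phi$ of the deck group acts on them as the time-one map of the action
function $\xi$, or of $\xi+t$, which gives the same map. Let
$W=\widetilde Y\times\R\times\R/\Z$, with the form $dy\wedge d\theta$ on the last two
factors. It fibres over $D\times\R$, and the functions $t,y$ generate an action of a
2-torus on $W$ which commutes with $\phi$. Shrinking $D$, put
$$H(y,t)=y\,\frac{\alpha+\alpha't}{\beta+\beta't},$$
and let $\phi_H$ be the composition of $\phi$ with the time-one map of $H$. The latter
moves each point within its orbit under the 2-torus. Hence $\phi_H$ generates a free and
proper action of $\Z$, and $W/\phi_H\to D\times\R$ is a focus-focus fibration. Its
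action functions are $x=\xi+H$, $y$ and $t$. Since $H(y,0)=cy$, its base is a
neighborhood of $L$ in (\ref{eq:tube}). A Lagrangian section of $\widetilde Y$, together
with the equation $\theta=0$, gives a Lagrangian section.

The time-one map of the multivalued Hamiltonian $\pm\theta(\beta+\beta't)$ is a well
defined symplectomorphism $\hat h$ of $W$, because $\beta'$ is an integer. For the right
sign it replaces $y$ by $y+\beta+\beta't$. It fixes $\theta$ and the projection to $D$,
preserves the section, and commutes with $\phi$. Moreover
$H\circ\hat h=H+\alpha+\alpha't$, and the time-one map of $\alpha+\alpha't$ is the
identity. So $\hat h$ commutes with $\phi_H$, and it covers $h$. The quotient of
$W/\phi_H$ by $\hat h$ is the required fibration. The charts $D\times\R$, together with
the affine charts, define the smooth structure of $M$. The circle action generated by $t$ has fixed points, so its orbits are
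contractible.

The critical set $C$ of $\pi$ has codimension $4$. On $X\setminus C$ the kernel of
$d\pi$ is a Lagrangian subbundle isomorphic to $\pi^*T^*M$, whose complexification is
the tangent bundle. If $M$ is orientable, it follows that $c_1$ vanishes on
$X\setminus C$. The restriction $H^2(X,\Z)\to H^2(X\setminus C,\Z)$ is injective, so
$c_1(X)=0$. $\square$

\medskip
Note that the construction depends smoothly on the parameters $\alpha,\beta$ and on the
position of the tubes. Recall also that a topological 3-manifold has only one smooth
structure up to diffeomorphism, so the base needs to be identified only up to homeomorphism.

\section{Orbit spaces: surgery and topology}
\label{section:orbit}

Our main result is the following.

\begin{thm}
\label{thm:main}
Let $M$ be a closed connected orientable 3-manifold and $r$ a positive integer. There
are a closed symplectic 6-manifold $(X,\omega)$ and a focus-focus fibration
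$\pi:X\to M$ with a Lagrangian section, such that: \\
i) $c_1(X)=0$, and $\pi$ induces an isomorphism of fundamental groups; \\
ii) the quadratic form $\delta\mapsto\int_X\delta^2\wedge\omega$ on $H^2(X,\R)$ is
positive definite on a subspace of dimension $r$.
\end{thm}

The fibration is constructed in this section, and its remaining properties are checked
in the next one. We begin with the surgery operation.

View $T=\R^2/\Z^2$ as the square $Q=[-\frac12,\frac12]^2$ with opposite sides
identified, and let $e_1,e_2$ be the standard basis. Denote by $a$ and $b$ the circles
formed by the horizontal and by the vertical sides. For small $\rho>0$ put
$$V_\rho=\bigl(T\setminus[-\tfrac12+\rho,\tfrac12-\rho]^2\bigr)\times(-\rho,\rho)
\subset T\times\R .$$
This is a thin neighborhood of $(a\cup b)\times\{0\}$. A \emph{cross} in a manifold with
a focus-focus structure is an integral affine embedding of some $V_\rho$ into the regular
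part. The image of $a\times\{0\}$ is its \emph{core}. To \emph{twist} the core $k$ times
is to cut along a narrow annulus $a\times[t_1,t_2]$ and to reglue by the $k$-th power of a Dehn
twist. This is the Dehn surgery which kills $\mu+k\lambda$, where $\mu$ is a suitably
oriented meridian of the core and $\lambda$ is a parallel translate of it.

\begin{prop}
\label{prop:surgery}
Given a focus-focus structure, a cross and an integer $k$, the manifold obtained by
twisting the core $k$ times carries a focus-focus structure which coincides with the
given one outside a compact subset of the cross.
\end{prop}

The proof uses a model made of flat tori of varying shape. Let $A,B$ be continuous
piecewise affine maps from an open interval to $\R^2$, with derivatives in $\Z^2$ and
with $\det(A,B)>0$. Let $Q_t$ be the parallelogram with sides $A(t),B(t)$ centered at
the origin. Denote by $Z(A,B)$ the manifold obtained from the solid
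$\bigcup_tQ_t\times\{t\}\subset\R^3$ by identifying the opposite sides of each $Q_t$ by
translation. A value of $t$ at which $A'$ or $B'$ jumps will be called a \emph{corner}.

\begin{lem}
\label{lem:corner}
Suppose that there are finitely many corners, and that at each of them: \\
1) only one of $A',B'$ jumps, and the jump is a primitive vector; \\
2) the derivative of the area $\det(A,B)$ jumps strictly downwards. \\
Then the affine structure of the interior of the solid extends to a focus-focus
structure on $Z(A,B)$, with one singular circle, of conormal $dt$, for each corner.
\end{lem}

{\it Proof}. Over an interval without corners, $Z(A,B)$ is the quotient of an open
subset of $\R^3$ by the group generated by the integral affine maps
$({\bf x},t)\mapsto({\bf x}+A(t),t)$ and $({\bf x},t)\mapsto({\bf x}+B(t),t)$.

By symmetry it remains to consider a corner of $B$, which we place at $t=0$. Near it
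$A$ is affine, and $B(t)=B_0(t)-t_+v$ with $B_0$ affine and $v$ primitive. Condition 2)
says that $\det(A(0),v)>0$. Over a short interval, $Z(A,B)$ is obtained from the slab
between the faces $\pm\frac12B(t)+\R A(t)$ by dividing by
$h({\bf x},t)=({\bf x}+A(t),t)$ and gluing the faces by translation by $B(t)$. The only
points at which the affine structure is not yet defined are those of the glued face with
$t=0$.

Choose integral affine coordinates $(x',y)$ on $\R^2$ with $v=\partial/\partial x'$ and
with origin on the line $-\frac12B(0)+\R A(0)$. Since $\det(A,v)$ and $\det(A,B)$ are
both positive, $v$ points into the slab along the face $-\frac12B+\R A$. Let $R_+$ be a
collar of this face. Let $R_-$ be a collar of the other face, moved by the integral
affine translation $-B_0(t)$. At each level $R_-$ lies on the side of smaller $x'$, and
between $R_-$ and $R_+$ there is a gap of width $t_+$ in the direction $v$. The gluing
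closes this gap. So if we put
$$x=x'\ \text{ on }R_-,\qquad x=x'-t_+\ \text{ on }R_+,$$
then $(x,y,t)$ are continuous coordinates on the glued space. They are affine for
$t\neq0$ and in the interior of $R_-$, while $(x+t_+,y,t)$ are affine for $t\neq0$ and
in the interior of $R_+$. Write $A(t)=(\alpha+\alpha't,\beta+\beta't)$ in the new coordinates.
Then $\beta\ne0$, because $A(0)$ is not parallel to $v$, and the two collars meet the
level $t=0$ along the two sides of the line $x=(\alpha/\beta)y$. This is
the structure (\ref{eq:tube}), and $h$ has the required form. $\square$

\medskip
The area is quadratic in $t$ between corners, and it can be convex there. This allows it
to return to its initial value and slope, although all its corners are concave. Fix an
integer $m\ge2$ and put $\tau=1/(m^2+1)$. Let $u_1,u_2$ be the compactly supported
piecewise affine functions with the following corners and values:
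$$
\begin{array}{c|cccc}
t&0&3\tau&4\tau&7\tau\\ \hline
u_1&0&3\tau&3\tau&0
\end{array}
\qquad\qquad
\begin{array}{c|cccc}
t&\tau/2&5\tau/2&9\tau/2&13\tau/2\\ \hline
u_2&0&2\tau&2\tau&0
\end{array}
$$
Their slopes are $0$ and $\pm1$. Define
\begin{equation}
\label{eq:block}
A(t)=e_1+u_2(t)\,(-1,m),\qquad B(t)=e_2+u_1(t)\,(-m,-1).
\end{equation}

\begin{lem}
\label{lem:block}
The pair (\ref{eq:block}) satisfies the hypotheses of Lemma \ref{lem:corner}.
\end{lem}

{\it Proof}. The eight corners are distinct, and the jumps $\pm(-1,m)$, $\pm(-m,-1)$ are
primitive. We have
\begin{equation}
\label{eq:area}
\det(A,B)=(1-u_1)(1-u_2)+m^2u_1u_2=1-u_1-u_2+u_1u_2/\tau,
\end{equation}
and the first expression is positive. If $u_1'$ jumps by $\epsilon=\pm1$, the derivative of
(\ref{eq:area}) jumps by $\epsilon(u_2/\tau-1)$. At the two outer corners of $u_1$ we have
$\epsilon=1$ and $u_2=0$, and at the two inner ones $\epsilon=-1$ and $u_2=2\tau$. In the same
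way, a jump $\epsilon$ of $u_2'$ contributes $\epsilon(u_1/\tau-1)$. At the outer corners of
$u_2$ we have $\epsilon=1$ and $u_1=\tau/2$, and at the inner ones $\epsilon=-1$ and
$u_1=5\tau/2$. All eight jumps are negative. $\square$

\medskip
We call the resulting structure a \emph{block}. We have $Q_t=Q$ for $t\notin[0,7\tau]$,
and $|A-e_1|,|B-e_2|\le3\sqrt\tau$ for all $t$. Given $\rho$, take $m$ so large that
$7\tau<\rho$ and that all $Q_t$ contain the square $[-\frac12+\frac\rho2,\frac12-\frac\rho2]^2$ in their
interior. Then the block coincides with the standard $T\times\R$ outside a compact subset
of $V_\rho$. It is homeomorphic to $T\times\R$ relative to the complement of that subset:
map $Q$ onto $Q_t$, continuously in $t$, by the identity on the smaller square and
affinely on each side. \emph{Thus a block can be inserted into any cross without changing
the manifold.} With $m$ larger still, any given number of blocks can be inserted one
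above another.

\medskip
{\it Proof of Proposition \ref{prop:surgery}}. Insert two blocks, over $[0,7\tau]$ and
over $[8\tau,15\tau]$, with $15\tau<\rho$. For $7\tau\le t\le8\tau$ we have $Q_t=Q$, and
the two horizontal sides are circles glued by translation by $e_2$. Glue them instead by
translation by
$$e_2+k\,\frac{t-7\tau}{\tau}\,e_1 .$$
Since $e_1$ is a period, the gluing is unchanged at both ends of the interval.
Topologically we have twisted the core $k$ times.

The new gluing is integral affine because $1/\tau$ is an integer. It remains to examine
the levels $7\tau$ and $8\tau$. Near them $A=e_1$, so the slab in the proof of Lemma
\ref{lem:corner} is unchanged, and only the vector $B$ by which its faces are glued has
been altered, by a multiple of $e_1$. The jump of $B'$ was $(-m,-1)$ at both levels, and
it has become
$$w=(-m\pm k/\tau,\ -1).$$
This vector is primitive, and $\det(e_1,w)=-1<0$. So Lemma \ref{lem:corner} still applies
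near these two levels. $\square$

\medskip
We now need a manifold with many crosses. The next lemma is well known (cf.
\cite{GHK}).

\begin{lem}
\label{lem:sphere}
The affine structure of the sphere $T/\pm1$ can be changed, in arbitrarily small
neighborhoods of its four cone points, into one with 24 singular points of the form
(\ref{eq:node}).
\end{lem}

{\it Proof}. The rays spanned by $v_0=(1,0)$, $v_1=(1,1)$, $v_2=(0,1)$, $v_3=(-1,1)$
divide $\R^2/\pm1$ into four sectors, each isomorphic to the standard quadrant. With
$v_{i+4}=-v_i$ we have $v_{i-1}+v_{i+1}=n_iv_i$, where $(n_i)=(2,1,2,1)$. Near the $i$-th
ray write points as $\xi v_i+tv_{i+1}$ for $t\ge0$ and as $\xi v_i-tv_{i-1}$ for
$t\le0$. The affine coordinates across the ray are $(\xi+n_it_+,t)$.

Keep the sectors, but use the coordinates $(\xi,t)$ across each ray near the vertex. The
four quadrants then form a standard plane there. Moving outwards along the $i$-th ray,
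raise the coefficient of $t_+$ from $0$ to $n_i$ in steps of one. Each step is a point of
the form (\ref{eq:node}), and beyond the last step nothing has changed. $\square$

\medskip
Denote this sphere by $S$. The product $M_0=S\times\R/\Z$ has a focus-focus structure.
We write $(x_1,x_2,z)$ for the coordinates on its unmodified part, defined up to a common
sign of $x_1,x_2$.

\medskip
{\it Construction of the fibration in Theorem \ref{thm:main}}. The manifold $M$ has an
open book decomposition whose page $P$ is a sphere with $n\ge1$ holes
\cite[\S10K]{Rolfsen}, \cite{Etnyre}. That is, $M$ is obtained from the mapping torus of a
diffeomorphism $\psi$ of $P$, equal to the identity near $\partial P$, by gluing in solid
tori so that the circles $\{{\rm pt}\}\times S^1$, ${\rm pt}\in\partial P$, bound discs.

\emph{Step 1: geodesics on the page.} Take points $o_1,\dots,o_n$ in convex position in
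the plane, numbered in order. For each interval $I\subset\{1,\dots,n\}$ choose a line of
rational slope which has the $o_i$, $i\in I$, strictly on one side and the other points
strictly on the other. For each $i$ choose also a line of rational slope which passes
through $o_i$ and through none of the other points.

Let $o\in T$ be a point whose coordinates, together with $1$, are linearly independent
over ${\mathbb Q}$. A closed geodesic of $T$ through $o$ contains no point of order at most two,
so it is disjoint from its negative and embeds in $T/\pm1$. Consider these geodesics for
the finitely many slopes just chosen and for the two coordinate directions. Perform the
modification of Lemma \ref{lem:sphere} away from them. Then shrink our configuration by a
homothety and place it in a very small round disc $E$ centered at $o$. Each chosen line
now extends to a simple closed geodesic of $S$ which meets $E$ in a single chord. Call
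these geodesics $\ell_I$ and $\ell'_i$ respectively.

Identify $P$ with the complement in $S$ of tiny discs around the $o_i$. Since
$S\setminus E$ is a disc, $\ell_I$ is isotopic in $P$ to the convex curve in $E$ which
surrounds the $o_i$, $i\in I$. The mapping class group of $P$, relative to the boundary,
is generated by the Dehn twists about the convex curves surrounding one or two of the
points: it is a quotient of the framed pure braid group, and these twists are the usual
generators \cite{FM,MM}. For $j>i+1$, the lantern relation applied to $o_i$, the group of points
$o_{i+1},\dots,o_{j-1}$, and $o_j$ expresses the twist around $\{o_i,o_j\}$ through twists
around intervals. Hence the twists about the $\ell_I$ generate the whole group.

\emph{Step 2: crosses.} If $\ell$ is one of our geodesics, or a nearby parallel one, then
the torus $\ell\times\R/\Z$ has a neighborhood in $M_0$ affinely isomorphic to
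$T\times(-\rho,\rho)$. So for $o'\in\ell$ and $z\in\R/\Z$, a thin neighborhood of
\begin{equation}
\label{eq:cross}
(\ell\times\{z\})\cup(\{o'\}\times\R/\Z)
\end{equation}
is a cross, and either of the two circles can serve as its core. Such crosses can be
taken disjoint if the heights $z$ are distinct and no point $o'$ lies on the geodesic of
another cross.

Let $\psi_0$ be the product of the twists about the $n$ boundary circles of $P$, and
write $\psi\psi_0^{-1}$ as a word in the twists about the $\ell_I$. For each letter take a
cross (\ref{eq:cross}) with horizontal core $\ell\times\{z\}$, where $\ell$ is a new
nearby parallel copy of the corresponding $\ell_I$. Arrange the heights in the order of
the word. For each $i$ take also a cross (\ref{eq:cross}) with $\ell=\ell'_i$ and with
vertical core $\{o_i\}\times\R/\Z$. Distinct closed geodesics meet in finitely many
points, so all these crosses can be chosen disjoint.

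We add one more cross, which will be used in Section \ref{section:total}. Take a point
$(x_1^0,x_2^0,z^0)$ of $T\times\R/\Z$ with $(x_1^0,x_2^0)$ near $o$, and the two closed
geodesics through it in the directions $(1,0,0)$ and $(0,1,1)$. As $2x_1^0$ and $2x_2^0$
are not integers, their union is disjoint from its image under
$(x_1,x_2,z)\mapsto(-x_1,-x_2,z)$. It therefore gives a cross in $M_0$, for which
$dt=dz-dx_2$. For a generic choice of the point it is disjoint from the previous
crosses. We call it the \emph{slanted} cross.

\emph{Step 3: surgery.} Twist each horizontal core $\pm1$ times, according to the exponent
of its letter. This replaces $P\times\R/\Z$ by the mapping torus of $\psi\psi_0^{-1}$
\cite{Lickorish}. Twisting a vertical core $\pm1$ times fills the corresponding boundary
torus so that $\lambda\pm\mu$ bounds a disc, where $\mu$ is the boundary of the page and
$\lambda=\{{\rm pt}\}\times\R/\Z$. The mapping tori of $\psi\psi_0^{-1}$ and of $\psi$ are
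homeomorphic, and for one of the two signs $\lambda\pm\mu$ is the circle
$\{{\rm pt}\}\times S^1$ of the latter. With this sign the result is $M$.

By Proposition \ref{prop:surgery}, $M$ carries a focus-focus structure. Insert $r$ blocks
into the slanted cross, and apply Proposition \ref{prop:realize}. We obtain a focus-focus
fibration $\pi:X\to M$ with a Lagrangian section $\sigma$ and with $c_1(X)=0$. $\square$

\section{Total space: fundamental group and volume}
\label{section:total}

The two propositions of this section complete the proof of Theorem \ref{thm:main}. As
before, $X^\circ=\pi^{-1}(M\setminus\Delta)$ and $C$ is the critical set.

\begin{prop}
The map $\pi$ induces an isomorphism $\pi_1(X)\to\pi_1(M)$.
\end{prop}

{\it Proof}. The elements of $\Lambda$ which represent contractible loops in $X$ form a
subgroup $\Lambda_0$. It is invariant under parallel transport, and contains the
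conormals of all tubes. Let us evaluate it on the unmodified part of $M_0$, which is
connected. The singular points on the rays $v_0$ and $v_1$ in Lemma \ref{lem:sphere} give
$dx_2$ and $dx_1-dx_2$. The blocks in the slanted cross give $dz-dx_2$. Hence
$\Lambda_0=\Lambda$.

The complement of $X^\circ$ has codimension $2$, so $\pi_1(X^\circ)$ maps onto $\pi_1(X)$.
The former group is generated by loops in a fibre and loops in the section. It follows
that $\sigma_*:\pi_1(M)\to\pi_1(X)$ is onto. It is injective because
$\pi\circ\sigma={\rm id}$. $\square$

\begin{prop}
There are classes $\delta_1,\dots,\delta_r\in H^2(X,\R)$ such that the matrix
$\bigl(\int_X\delta_i\wedge\delta_j\wedge\omega\bigr)$ is positive definite.
\end{prop}

{\it Proof}. We vary the sizes of the $r$ blocks in the slanted cross. In the $i$-th
block, with $t$ measured from its first corner, replace $u_1(t),u_2(t)$ by
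$s_iu_1(t/s_i),s_iu_2(t/s_i)$. The slopes are unchanged, and the inequalities in Lemma
\ref{lem:block} persist for $s=(s_1,\dots,s_r)$ near $(1,\dots,1)$. Proposition
\ref{prop:realize} gives a smooth family $(X_s,\omega_s)$, whose cohomology groups we
identify with those of $X$.

We claim that $[\omega_s]$ is an affine function of $s$. First, $H_2(X,\R)$ is spanned by
cycles in the section and cycles in $X^\circ$. Indeed, every class is represented in
$X\setminus C$, and after subtracting a cycle in the section we may assume that it is
killed by $\pi_*$. For each component $\Delta_j$ of $\Delta$, the set
$\pi^{-1}(\Delta_j)\setminus C$ is connected, and $\pi$ is a submersion along it. By the
Thom isomorphism, $\pi_*$ maps $H_2(X\setminus C,X^\circ)$ isomorphically onto
$H_2(M,M\setminus\Delta)$. So our class comes from $X^\circ$.

The form $\omega_s$ vanishes on the section. The torus bundle $X_s^\circ$ depends only on
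the linear holonomy, which is independent of $s$. In action-angle coordinates
$\omega_s=\sum dI_j\wedge d\theta_j$, so its class on $X^\circ_s$ depends linearly on the
translational part of the affine holonomy (cf. \cite[\S3.1.1]{KS}). The only gluing maps
which depend on $s$ are the translations by the affine pieces of $A(t)$ and $B(t)$. These
have constant slopes, and their constant terms are affine in $s$. This proves the claim.

Write $[\omega_s]=[\omega]+\sum(s_i-1)\delta_i$. Then
$\int_X\delta_i\wedge\delta_j\wedge\omega$ is the Hessian at $s=(1,\dots,1)$ of the volume
$\int\omega_s^3/6$, which equals the affine volume of the base. By (\ref{eq:area}) this
volume is a constant plus $\sum_if(s_i)$, where
$$f(s)=-s^2\int(u_1+u_2)\,dt+\frac{s^3}{\tau}\int u_1u_2\,dt .$$
We have $\int(u_1+u_2)\,dt=20\tau^2$. Since $u_1\ge u_2$, we also have
$\int u_1u_2\,dt\ge\int u_2^2\,dt=40\tau^3/3$. Hence
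$f''(1)\ge-40\tau^2+80\tau^2>0$. $\square$

\medskip
In particular $b_2(X)\ge r$. If $\omega$ is a K\"ahler form, the Hodge--Riemann relations
say that the quadratic form in Theorem \ref{thm:main} has exactly $1+2h^{2,0}$ positive
squares. As $c_1=0$, the theorems of Yau and Bochner imply that the holomorphic 2-forms
are parallel for a Ricci-flat metric, so $h^{2,0}\le3$. Thus $\omega$ is not K\"ahler for
any complex structure once $r\ge8$. Taking $M=S^3$, we get:

\begin{cor}
\label{cor:sphere}
There are infinitely many homotopy types of closed simply connected non-K\"ahler
symplectic 6-manifolds with $c_1=0$ which admit a focus-focus fibration over $S^3$ with a
Lagrangian section.
\end{cor}

\section{Examples and remarks}
\label{section:examples}

Each twist creates 16 singular circles, whatever the value of $k$. Some bases can
therefore be obtained quite economically.

1. {\it The sphere and lens spaces}. Twisting one vertical circle of $S\times\R/\Z$ a
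total of $k$ times gives the circle bundle over $S^2$ with Euler number $\pm k$. So $S^3$
and all the lens spaces $L(k,1)$ have focus-focus structures with 40 singular circles.

2. {\it Hyperbolic manifolds}. The complement of three disjoint coordinate circles in the
flat 3-torus is the complement of the Borromean rings. These circles are the cores of
three disjoint crosses, and twisting them gives all integral surgeries on the rings.
Hence the Poincar\'e sphere and infinitely many closed hyperbolic manifolds have
focus-focus structures with 48 singular circles.

3. {\it More degrees of freedom}. Multiplying by the regular fibration of a symplectic
torus, we see that $M\times T^{d-3}$ is a base with only focus-focus singularities, for
every closed orientable 3-manifold $M$ and every $d\ge3$. So for every $d\geq 3$ the
fundamental group of the base can contain a free group of rank two.

\medskip
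The area $\det(A,B)$ in a block is the Duistermaat--Heckman function of the circle
action generated by $t$. The idea that its concave corners can be compensated by convex
stretches, when the reduced spaces are 4-tori, comes from McDuff's non-Hamiltonian circle
action \cite{McDuff} and Karshon's counterexample to log-concavity \cite{Karshon}. What is
added here is that the effect can be confined to a thin neighborhood of two closed
geodesics, and that it can be used to change the topology of the base.

Gross \cite{Gross} constructed topological torus fibrations of Calabi--Yau threefolds over
$S^3$, and Casta\~no Bernard and Matessi \cite{CBM} constructed Lagrangian ones from
affine 3-manifolds. In those works the singular set is in general a trivalent graph.
Ratiu, Wacheux and Zung \cite{RWZ} studied bases with focus-focus singularities in all
dimensions, and found that their convexity can fail. We know of no earlier closed
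three-dimensional base with only focus-focus singularities whose fundamental group is not
virtually solvable.

When no fibration is required, symplectic 6-manifolds with $c_1=0$ were already known to
be very diverse: Fine and Panov \cite{FP} realized all finitely presented fundamental
groups and arbitrarily large Betti numbers. On the complex side, Hashimoto and Sano
\cite{HS} found non-K\"ahler Calabi--Yau threefolds with unbounded $b_2$. Corollary
\ref{cor:sphere} shows that a Lagrangian fibration, even with a section and with the
mildest singularities, does not restore finiteness. A proof that K\"ahler Calabi--Yau
threefolds have finitely many topological types would thus need more than the existence
of such a fibration.

Two questions are left open. We do not know whether every closed non-orientable
3-manifold is a base. Nor do we know which 3-manifolds with boundary occur when elliptic
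singularities are also allowed.

\begin{thebibliography}{99}

\bibitem{CBM} R. Casta\~no Bernard and D. Matessi, \emph{Lagrangian 3-torus fibrations},
J. Differential Geom. 81 (2009), 483--573.

\bibitem{Duistermaat} J.J. Duistermaat, \emph{On global action-angle coordinates}, Comm.
Pure Appl. Math. 33 (1980), 687--706.

\bibitem{Etnyre} J.B. Etnyre, \emph{Lectures on open book decompositions and contact
structures}, Clay Math. Proc. 5 (2006), 103--141.

\bibitem{FM} B. Farb and D. Margalit, \emph{A primer on mapping class groups}, Princeton
Univ. Press, 2012.

\bibitem{FP} J. Fine and D. Panov, \emph{The diversity of symplectic Calabi--Yau
6-manifolds}, J. Topol. 6 (2013), 644--658.

\bibitem{Gross} M. Gross, \emph{Topological mirror symmetry}, Invent. Math. 144 (2001),
75--137.

\bibitem{GHK} M. Gross, P. Hacking and S. Keel, \emph{Mirror symmetry for log Calabi--Yau
surfaces I}, Publ. Math. IH\'ES 122 (2015), 65--168.

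\bibitem{HS} K. Hashimoto and T. Sano, \emph{Examples of non-K\"ahler Calabi--Yau 3-folds
with arbitrarily large $b_2$}, Geom. Topol. 27 (2023), 131--152.

\bibitem{Karshon} Y. Karshon, \emph{Example of a non-log-concave Duistermaat--Heckman
measure}, Math. Res. Lett. 3 (1996), 537--540.

\bibitem{KS} M. Kontsevich and Y. Soibelman, \emph{Affine structures and non-archimedean
analytic spaces}, Progr. Math. 244 (2006), 321--385; arXiv:math/0406564.

\bibitem{LS} N.C. Leung and M. Symington, \emph{Almost toric symplectic four-manifolds},
J. Symplectic Geom. 8 (2010), 143--187.

\bibitem{Lickorish} W.B.R. Lickorish, \emph{A representation of orientable combinatorial
3-manifolds}, Ann. of Math. 76 (1962), 531--540.

\bibitem{MM} D. Margalit and J. McCammond, \emph{Geometric presentations for the pure
braid group}, J. Knot Theory Ramifications 18 (2009), 1--20.

\bibitem{McDuff} D. McDuff, \emph{The moment map for circle actions on symplectic
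manifolds}, J. Geom. Phys. 5 (1988), 149--160.

\bibitem{RWZ} T. Ratiu, C. Wacheux and Nguyen Tien Zung, \emph{Convexity of singular
affine structures and toric-focus integrable Hamiltonian systems}, Mem. Amer. Math. Soc.
287 (2023); arXiv:1706.01093.

\bibitem{Rolfsen} D. Rolfsen, \emph{Knots and links}, Publish or Perish, 1976.

\bibitem{SYZ} A. Strominger, S.-T. Yau and E. Zaslow, \emph{Mirror symmetry is
$T$-duality}, Nuclear Phys. B 479 (1996), 243--259.

\bibitem{VuNgoc} S. V\~u Ng\d{o}c, \emph{On semi-global invariants for focus-focus
singularities}, Topology 42 (2003), 365--380.

\bibitem{Zung1} Nguyen Tien Zung, \emph{A note on focus-focus singularities},
Differential Geom. Appl. 7 (1997), 123--130.

\bibitem{Zung2} Nguyen Tien Zung, \emph{Symplectic topology of integrable Hamiltonian
systems, II: Topological classification}, Compositio Math. 138 (2003), 125--156.

\end{thebibliography}

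\end{document}
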